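# Dynamic Independent Set of Rectangles in Polylogarithmic Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Finding a largest set of pairwise disjoint rectangles in a given collection is a basic problem in computational geometry. In its dynamic version, axis-aligned rectangles are inserted and deleted, and a good solution must be available at all times. Previous data structures achieve either a logarithmic approximation factor with polylogarithmic update time, or a constant factor with polynomial update time. We show that this trade-off can be avoided. Our results are as follows.

- A deterministic data structure for $O(1)$-approximate independent set of rectangles with polylogarithmic worst-case update time. Bhore and Chan [SODA'25] obtained factor $O(1/\delta^2)$ with $n^{O(\delta)}$ amortized update time.
- An extension to weights in $[1,W]$, in which inserting or deleting a rectangle of weight $w$ takes $w\cdot\mathrm{polylog}(nW)$ time. For the static problem with arbitrary weights, we get an $O(1)$-approximation in $O(n\,\mathrm{polylog}\,n)$ time.
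- A data structure for $O(\log\log\tau)$-approximate piercing of rectangles, where $\tau$ is the optimum, with polylogarithmic expected amortized update time. The previous bound was $O(n^\delta)$.

## 1 Introduction

In the *maximum independent set of rectangles* problem, we are given $n$ axis-aligned rectangles in the plane and want as many pairwise disjoint ones as possible. In the *weighted* problem, we maximize their total weight. The problem is NP-hard and has applications to map labeling and admission control [3, 18].

A simple divide-and-conquer gives an $O(\log n)$-approximation in $O(n\log n)$ time [3]. Rounding the standard linear program (LP) gives factor $O(\log\log n)$, with or without weights [9, 10]. Mitchell [20] found the first constant-factor approximation for the unweighted problem, and the factor has since been lowered to $2+\varepsilon$ [13, 14]. These constant-factor algorithms are dynamic programs whose running times are polynomials of high degree.

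Henzinger, Neumann, and Wiese [17] began the study of the *dynamic* problem. With polylogarithmic update time, they obtained a constant factor for squares, but only a logarithmic factor for rectangles. Bhore, Nöllenburg, Tóth, and Wulms [8] obtained a constant factor with polylogarithmic update time for disks, and raised the question for rectangles, where no sublinear bound was known at the time. Bhore and Chan [7] then gave an $O(1/\delta^2)$-approximation with $n^{O(\delta)}$ amortized update time, for any $\delta>0$.

The approximation factor in [7] comes from the depth of a recursion with branching factor $n^\delta$. It therefore becomes unbounded as soon as we ask for $n^{o(1)}$ update time. This leaves a natural question: can a constant-factor approximation for rectangles be maintained in polylogarithmic time, as it can for squares and disks? To our knowledge, the literature does not contain even a static constant-factor algorithm with running time $n^{1+o(1)}$. We answer the question affirmatively.

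### 1.1 Results.

Table 1 compares our bounds with the previous ones.

1. For unweighted rectangles, we maintain an $O(1)$-approximate independent set in polylogarithmic time per update (Theorem 4.1). The data structure is deterministic, the bound holds in the worst case, and the coordinates may be arbitrary real numbers.
2. The same data structure handles weights in $[1,W]$, with update time proportional to the weight of the updated rectangle, up to polylogarithmic factors. For large weights, this does not supersede [7, 17], which have larger approximation factors but no such dependence.
3. For the static problem with arbitrary weights, we compute an $O(1)$-approximation deterministically in $O(n\,\mathrm{polylog}\,n)$ time (Theorem 3.7).
4. For the *piercing* problem, which asks for the minimum number $\tau$ of points that hit all rectangles, we maintain an $O(\log\log\tau)$-approximation in polylogarithmic expected amortized time (Theorem 5.2). The earlier update bounds were $\widetilde O(\sqrt n)$ [2] and $O(n^\delta)$ [7].

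| Problem | Previous factor | Previous time | New factor | New time |
|---|---|---|---|---|
| Dynamic independent set | $O(\log n)$ | polylog [17] | $O(1)$ | polylog |
| | $O(1/\delta^2)$ | $n^{O(\delta)}$ [7] | | |
| Static independent set | $O(1/\delta^2)$ | $n^{1+O(\delta)}$ [7] | $O(1)$ | $n\,\mathrm{polylog}\,n$ |
| Static weighted independent set | $O(\delta^{-2}\log\log n)$ | $n^{1+O(\delta)}$ [7] | $O(1)$ | $n\,\mathrm{polylog}\,n$ |
| Dynamic piercing | $O(\delta^{-2}\log\log\tau)$ | $n^{O(\delta)}$ [7] | $O(\log\log\tau)$ | polylog |

**Table 1.** Fast algorithms for rectangles. For dynamic problems, the time is per update. The new piercing result is randomized.

Our constants and the exponents of our logarithms are large, and we have not tried to optimize them.

### 1.2 Techniques.

Our starting point is the approach of Chan, He, Suri, and Xue [12] to dynamic geometric set cover, which builds on [1, 11]. They apply a dichotomy inside each cell of a decomposition. A *small* subproblem is solved from scratch with a few range queries, regardless of how many objects it contains. A *large* subproblem can pay for an additive error. We also borrow their nonuniform grids and their separate treatment of light and heavy canonical rectangles. Our solution has three parts.

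1. **Solving the LP in time near-linear in the optimum.** As in [11, 12], we run a multiplicative weight update (MWU) method on top of range searching structures. The method maintains a mass distribution on the plane and repeatedly needs an input rectangle of small mass. A direct search is too slow, since $k$ points of mass can already define $\Theta(k^2)$ maximal empty rectangles.

   Our main idea is to apply the dichotomy *inside this search*, measuring a cell by its current mass. We assign each rectangle to its smallest enclosing dyadic cell. In a light cell, a nonuniform grid of polylogarithmic size is accurate enough. A heavy cell is skipped. This costs at most one rectangle of the optimal solution, and the mass of the cell pays for it. Because we solve one global LP, the approximation factor does not depend on the number of levels.

   The MWU analysis follows [15, 19]. Agarwal, Har-Peled, Raychaudhury, and Sintos [2] previously ran MWU for rectangles in polylogarithmically many rounds, and used a similar family of grids to construct weak nets. Snapping rectangles to a small grid is also the basic step in [7].

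2. **Rounding in near-linear time.** The rounding procedures of [9, 10] lose a factor of $O(\log\log n)$, so we develop one that loses a constant and is fast enough for our purpose. It distinguishes crossing intersections from corner intersections, as in [18]. We peel off fractional layers that have no crossings and that dominate the remaining rectangles on every horizontal line. On a single line, this process behaves like first-fit coloring of intervals. We can therefore bound the number of layers by adapting the column construction of Pemmaraju, Raman, and Varadarajan [21]. The best layer is rounded by the fractional local ratio method [5].

3. **Rebuilding in the background.** An unweighted update changes the optimum by at most one. A solution of size $k$ thus remains good for $\Omega(k)$ updates, which leaves time to compute the next one. This step is standard [7, 16].

### 1.3 Preliminaries.

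Rectangles are closed and axis-aligned, and we write $R=R_x\times R_y$. The current set of rectangles is $S$. Each $R\in S$ has a weight $w(R)\in[1,W]$, where $W$ is a power of two, and $W=1$ in the unweighted case. We write $\mathsf{opt}$ for the maximum weight of an independent set.

We assume that an upper bound $n\ge2$ on $|S|$ is known. Otherwise, rebuilding whenever $|S|$ doubles or halves gives the same bounds in the amortized sense. We work on the real RAM, logarithms have base 2, and $\widetilde O$ hides powers of $\log(nW)$. As in [12], *size*, *membership*, and *reporting* queries ask for the value of the maintained solution, whether it contains a given object, and the list of its objects.

The *depth* of a point in a multiset of rectangles is the number of members containing it. The depth of the multiset is the maximum over all points. Pairwise intersecting rectangles share a point, so the depth of a multiset is determined by its intersection graph.

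We order the interval endpoints on each axis by value. At ties, lower endpoints precede upper endpoints, and remaining ties are broken by identifiers. Replacing the endpoints by distinct integers that increase along this order preserves the intersection graph.

We use three known tools. The first is the range tree, which supports updates and orthogonal range queries in any fixed dimension, deterministically and in polylogarithmic worst-case time, plus the output size [23]. The other two are as follows.

**Lemma 1.1 ([6, 22]).** *One can maintain increasing integer labels, from a range of size $O(n)$, on an ordered list of at most $n$ elements. An insertion or deletion takes $O(\log^2n)$ deterministic worst-case time, and so changes $O(\log^2 n)$ labels.*

**Lemma 1.2 ([24, Theorem 1]).** *Consider a feasible system $Ax\le a$, $A'x\ge a'$, $x\ge0$, with nonnegative coefficients of which $z$ are nonzero. For any constant $\varepsilon>0$, one can deterministically find $x\ge0$ with $Ax\le(1+\varepsilon)a$ and $A'x\ge a'$ in $O(z\log z)$ time.*

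## 2 Fractional Independent Set

In this section, we compute a multiset of rectangles of $S$ that has depth at most $D=\widetilde O(1)$ and weight $\Omega(D\cdot\mathsf{opt})$. The computation takes $\widetilde O(\mathsf{opt})$ time. We assume that $S\ne\emptyset$ and that all weights are powers of two. Rounding the weights down loses a factor of at most 2, which we account for at the end.

#### Data structures.

We apply Lemma 1.1 to the endpoints on each axis and use the labels as coordinates. The labels lie in $\{0,\dots,N-1\}$ for some $N=2^L=O(n)$. In this section, we identify a rectangle with the set of its points in $U=\{0,\dots,N-1\}^2$. This does not affect intersections or depth.

A *dyadic interval* of level $i\in\{1,\dots,L\}$ is a set $\{a2^i,\dots,(a+1)2^i-1\}$ of labels, where $a$ is an integer. Its *center* is the last element of its left half. A *cell* is a product of two dyadic intervals. Its *type* is the pair of their levels, and its *center* is the pair of their centers. There are $L^2$ types, and the cells of each type partition $U$.

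Let $B(R)$ be the smallest cell containing a rectangle $R\in S$. Each projection of $R$ meets both halves of the corresponding dyadic interval, so *$R$ contains the center of $B(R)$*.

The *bucket* $(B,w)$ consists of the rectangles $R\in S$ with $B(R)=B$ and $w(R)=w$. We keep the nonempty buckets in a balanced search tree. Each bucket stores its rectangles in a four-dimensional range tree. Given a query rectangle $Q$, it can then find a member contained in $Q$, if there is one, in $\widetilde O(1)$ time. An update to $S$ relabels $O(\log^2n)$ rectangles, which we delete from their buckets and reinsert. Hence an update takes $\widetilde O(1)$ worst-case time.

Let $K$ be the number of nonempty buckets, and set
$$\Delta=L^2(1+\log W).$$
Every point lies in the cells of at most $\Delta$ buckets. For a fixed type and weight, choosing one rectangle from each nonempty bucket gives an independent set. Therefore
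$$K\le\min\{n,\ \Delta\cdot\mathsf{opt}\}.\tag{2.1}$$

#### Mass queries.

Set
$$q=1+1/\Delta,\qquad J=\lceil\log(6N^2W)\rceil,\qquad D=2J\Delta.$$
For a multiset $M$ of rectangles, the *mass* of a point $p\in U$ is $\mu(p)=q^{d(p)}$, where $d(p)$ is the depth of $p$ in $M$. For $Q\subseteq U$, let $\mu(Q)=\sum_{p\in Q}\mu(p)$.

**Lemma 2.1.** *A multiset $M$ of depth at most $D$ can be preprocessed in $\widetilde O(|M|+1)$ time so that $\mu(Q)$ can be computed in $\widetilde O(1)$ time for any rectangle $Q$.*

*Proof.* We sweep the rows of $U$ upward. At row $y$, column $x$ carries the pair $(u,s)$, where $u=\mu(x,y)$ and $s=\sum_{y'<y}\mu(x,y')$. An *event row* is row 0, or a row whose set of rectangles differs from that of the row below.

Advancing by $g$ rows to the next event row first maps every pair to $(u,s+gu)$. Each rectangle that has ended then maps the pairs of its columns to $(u/q,s)$. Finally, each rectangle that starts maps the pairs of its columns to $(qu,s)$. The sweep thus applies $O(|M|+1)$ linear maps, each to an interval of columns.

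We use a segment tree over the columns, in which each node stores a sum of pairs and a pending $2\times2$ matrix. With lazy propagation, it applies a map to an interval, or sums the pairs in an interval, in $O(\log N)$ operations. We keep all versions by path copying. Initially every pair is $(1,0)$, so the first version needs only one node per level.

To compute the mass below row $y$ in an interval of columns, take the version of the last event row $y_0\le y$. If the pairs in that interval sum to $(u,s)$, the mass is $s+(y-y_0)u$. The value $\mu(Q)$ is a difference of two such masses. The stored numbers are sums of at most $N^2$ powers $q^a$ with $|a|\le D$, so they are rationals with $\widetilde O(1)$ bits. ∎

#### Light and heavy cells.

The following lemma replaces a cell of small mass by a small grid.

**Lemma 2.2.** *Let $B$ be a cell and let $\theta>0$ satisfy $\mu(B)\le L^2\theta$. With $\widetilde O(1)$ mass queries, one can construct a family $\mathcal G(B,\theta)$ of $O(L^8)$ rectangles with the following property. For every rectangle $R\subseteq B$, there are $R^+\in\mathcal G(B,\theta)$ and $R^-\in\mathcal G(B,\theta)\cup\{\emptyset\}$ such that*
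$$R^-\subseteq R\subseteq R^+\qquad\text{and}\qquad\mu(R^+)-\mu(R^-)\le\theta/2.$$

*Proof.* We partition the columns of $B$ into vertical slabs, from left to right. The longest initial run of columns whose mass within $B$ is at most $\theta/8$ forms a slab, unless it is empty. The next column forms a slab by itself. We repeat this on the remaining columns, finding each run by binary search.

Every repetition except possibly the last removes mass greater than $\theta/8$, so there are $O(L^2)$ slabs. Each slab is a single column or has mass at most $\theta/8$. We partition the rows of $B$ in the same way. Let $\mathcal G(B,\theta)$ consist of all rectangles aligned with the resulting grid.

Let $R^+$ be the union of the grid boxes that meet $R$, and let $R^-$ be the union of those contained in $R$. A point of $R^+\setminus R^-$ lies in a slab whose range of columns, or of rows, is only partly covered by the corresponding projection of $R$. There are at most four such slabs. None is a single column or row, so their total mass is at most $\theta/2$. ∎

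We *probe* a bucket $(B,w)$ with a threshold $\lambda$ as follows. If $\mu(B)>L^2\lambda w$, we call the bucket *heavy*, and the probe fails. Otherwise, for every $Q\in\mathcal G(B,\lambda w)$ with $\mu(Q)\le2\lambda w$, we search the bucket for a rectangle contained in $Q$. The probe returns the first rectangle found, and fails if there is none. It takes $\widetilde O(1)$ time.

**Fact 2.3.** *If the probe returns $R$, then $\mu(R)\le2\lambda w(R)$. If it fails, then every $R$ in the bucket satisfies*
$$\mu(R)>\lambda w(R)\qquad\text{or}\qquad\mu(B(R))>L^2\lambda w(R).\tag{2.2}$$

*Proof.* The first statement is immediate. If some $R$ in the bucket violates (2.2), then the bucket is not heavy and $\mu(R^+)\le\frac32\lambda w$. Hence the search with $Q=R^+$ succeeds. ∎

#### Constructing a solution.

Let $\lambda_j=2^jN^2$. We start with $M=\emptyset$ and perform *phases* $j=1,\dots,J$. At the start of phase $j$, all nonempty buckets are declared *active*. While some bucket is active, we perform the following *round*:

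1. Build the structure of Lemma 2.1 for the current $M$.
2. Probe every active bucket with threshold $\lambda_j$, and deactivate each bucket whose probe fails.
3. Add all returned rectangles to $M$.

#### Correctness.

We first bound the depth of $M$.

**Lemma 2.4.** *The depth of $M$ never exceeds $D$.*

*Proof.* Suppose that a round increases the depth of a point $p$. Before the round, $\mu(p)\le2\lambda_JW$ by Fact 2.3. The round adds at most one rectangle per bucket, so it multiplies $\mu(p)$ by at most $q^\Delta<3$. Afterwards, $\mu(p)<6N^2W\cdot2^J\le2^{2J}$. Since $q^\Delta\ge2$, the depth of $p$ is at most $2J\Delta$. ∎

All rectangles in a bucket share a point, so each bucket returns at most $D$ rectangles in total. Hence $|M|\le DK$, and each phase has at most $D+1$ rounds.

Let $\Phi_j$ be the value of $\mu(U)$ at the end of phase $j$, with $\Phi_0=N^2$. Define $\varphi_j=\Phi_j/\lambda_j$, so that $\varphi_0=1$. The next lemma shows that the heavy cells pay for the rectangles we skip.

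**Lemma 2.5.** *For $j=1,\dots,J$, we have $\mathsf{opt}\le2\varphi_j$.*

*Proof.* Every nonempty bucket fails during phase $j$, and masses never decrease. At the end of the phase, every $R\in S$ therefore satisfies (2.2) with $\lambda=\lambda_j$.

Consider an independent set. Its members are disjoint, so those satisfying the first alternative have total weight at most $\Phi_j/\lambda_j$. Its members also have distinct cells $B(R)$, because each contains the center of its cell. Those satisfying the second alternative thus have total weight at most
$$\sum_{\text{cells }B}\frac{\mu(B)}{L^2\lambda_j}=\frac{L^2\Phi_j}{L^2\lambda_j}=\varphi_j.\qquad∎$$

We now bound the weight of $M$. Suppose that a round of phase $j$ adds a set $X$ of rectangles, of which $a(p)\le\Delta$ contain the point $p$. For $0\le a\le\Delta$, we have $q^a\le e^{a/\Delta}\le1+2a/\Delta$. With $\mu$ denoting the mass before the round, the total mass therefore increases by at most
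$$\frac2\Delta\sum_{p\in U}a(p)\mu(p)=\frac2\Delta\sum_{R\in X}\mu(R)\le\frac{4\lambda_j}\Delta\,w(X).$$
So phase $j$ adds weight at least
$$\frac{\Delta}{4\lambda_j}(\Phi_j-\Phi_{j-1})=\frac\Delta4\left(\varphi_j-\frac{\varphi_{j-1}}2\right).$$
Summing over all phases gives
$$w(M)\ge\frac\Delta8\left(\sum_{j=1}^J\varphi_j-1\right).\tag{2.3}$$
Since $J\ge4$ and $\mathsf{opt}\ge1$, Lemma 2.5 yields $w(M)\ge\Delta J\cdot\mathsf{opt}/32=D\cdot\mathsf{opt}/64$.

#### Running time.

There are at most $J(D+1)=\widetilde O(1)$ rounds. Each round preprocesses at most $DK$ rectangles and makes at most $K$ probes. The total time is thus $\widetilde O(K)$. Using (2.1), and restoring the factor 2 for the rounded weights, we obtain the following.

**Theorem 2.6.** *The set $S$ can be stored in a deterministic data structure with $\widetilde O(n)$ construction time and $\widetilde O(1)$ worst-case update time that supports the following query. In $\widetilde O(1+\min\{n,\mathsf{opt}\})$ time, it returns a multiset $M$ of rectangles of $S$ with depth at most $D=\widetilde O(1)$, size $\widetilde O(\min\{n,\mathsf{opt}\})$, and weight at least $D\cdot\mathsf{opt}/128$.*

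## 3 Static Independent Set

Let $M$ be a multiset of $m$ weighted rectangles with depth at most $D$. In this section, we find an independent set of weight $\Omega(w(M)/D)$ in $m\cdot\mathrm{poly}(D,\log m)$ time.

We treat copies as different rectangles and make all endpoints distinct as in Section 1.3. Copies of one rectangle still intersect each other. From now on, rectangles are again subsets of the real plane.

A *slice* of $R$ is a segment $R_x\times\{y\}$ with $y\in R_y$. For a nonnegative function $f$ on a family of rectangles, define
$$\mathrm{load}_f(p)=\sum_{R\ni p}f(R),\qquad w(f)=\sum_Rw(R)f(R),\qquad f(G)=\sum_{R\in G}f(R).$$
We say that $Q$ *crosses* $R$ if $Q_x\subsetneq R_x$ and $Q_y\supsetneq R_y$. This relation is a strict partial order. If $Q$ crosses $R$, then every slice of $R$ contains a slice of $Q$. A family is *crossing-free* if no member crosses another.

### 3.1 Crossing-free families.

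**Fact 3.1.** *If two members of a crossing-free family $F\subseteq M$ intersect, then one contains a corner of the other. Consequently, $F$ has at most $4D|F|$ intersecting pairs.*

*Proof.* Let $Q$ and $R$ intersect. Then $Q$ has a corner in $R$ unless $Q_x\supsetneq R_x$ or $Q_y\supsetneq R_y$. Likewise, $R$ has a corner in $Q$ unless $R_x\supsetneq Q_x$ or $R_y\supsetneq Q_y$. If both exceptions occur, they occur on different axes, and so one rectangle crosses the other. The bound on the number of pairs holds because each corner lies in at most $D$ rectangles. ∎

In particular, we can list all intersecting pairs by range reporting on the corners. The next lemma is a standard application of the fractional local ratio method [5]; we include the proof for completeness.

**Lemma 3.2.** *Let $F\subseteq M$ be crossing-free, and let $f:F\to\mathbb R_{\ge0}$ have load at most 3 everywhere. An independent set of weight at least $w(f)/24$ can be found in $m\cdot\mathrm{poly}(D,\log m)$ time.*

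*Proof.* Discard the rectangles with $f(R)=0$. Let $\Gamma(R)$ be the set of members intersecting $R$, including $R$. By Fact 3.1, every subfamily $G$ satisfies
$$\sum_{R\in G}f(R)\,f(\Gamma(R)\cap G)\le2\sum_{R\in G}f(R)\sum_{p\text{ corner of }R}\mathrm{load}_f(p)\le24f(G).$$
Hence every nonempty $G$ has a member $R$ with $f(\Gamma(R)\cap G)\le24$. Repeatedly removing such a member gives an order $R_1,R_2,\dots$. Define
$$a_i=\max\Bigl\{0,\ w(R_i)-\sum_{j<i,\ R_j\in\Gamma(R_i)}a_j\Bigr\}.$$
Then scan the order backward, selecting $R_i$ if $a_i>0$ and $R_i$ is disjoint from all rectangles selected so far. All these steps take time linear in the size of the intersection graph.

For every $i$, we have $w(R_i)\le\sum_{j\le i,\,R_j\in\Gamma(R_i)}a_j$, with equality if $a_i>0$. Multiplying by $f(R_i)$ and summing gives
$$w(f)\le\sum_ja_j\,f\bigl(\Gamma(R_j)\cap\{R_j,R_{j+1},\dots\}\bigr)\le24\sum_ja_j.$$
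On the other hand, every $R_j$ with $a_j>0$ belongs to $\Gamma(R_i)$ for some selected $R_i$ with $i\ge j$. So the selected rectangles have total weight at least $\sum_ja_j$. ∎

The next lemma supplies the layers that we will peel off.

**Lemma 3.3.** *For every finite family $F$ of rectangles, there is a function $f:F\to[0,1]$ such that the load is at most 2 everywhere, and every slice of every member contains a point of load at least 1.*

*Proof.* For $f\in[0,1]^F$ and $R\in F$, let
$$h_f(R)=\min_{y\in R_y}\ \max_{x\in R_x}\ \mathrm{load}_f(x,y).$$
This expression involves only finitely many different linear functions of $f$, so it is continuous in $f$. Let $\Psi(f)(R)$ be the point of $[0,1]$ closest to $f(R)+1-h_f(R)$. By Brouwer's theorem, the continuous map $\Psi:[0,1]^F\to[0,1]^F$ has a fixed point $f$.

If $h_f(R)<1$, the fixed-point condition forces $f(R)=1$, which contradicts $h_f(R)\ge f(R)$. Thus $h_f(R)\ge1$ for all $R$, which is the second property.

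If $h_f(R)>1$, the fixed-point condition forces $f(R)=0$. Hence every $R$ with $f(R)>0$ has a slice, at some height $y_R$, on which the load is at most 1.

Now fix a point $(x,y)$. Consider the rectangles $R$ that contain it and have $f(R)>0$ and $y_R\ge y$. If there are any, let $R_0$ be one with the smallest $y_R$. All of them contain the point $(x,y_{R_0})$, which lies on the chosen slice of $R_0$. Their $f$-values therefore sum to at most 1. The rectangles with $y_R<y$ are symmetric, so the load of $(x,y)$ is at most 2. ∎

The algorithm does not compute a fixed point. It uses Lemma 3.3 only to certify that a sparse LP is feasible.

**Lemma 3.4.** *Given a crossing-free family $F\subseteq M$, one can compute in $m\cdot\mathrm{poly}(D,\log m)$ time a function $f:F\to\mathbb R_{\ge0}$ such that the load is at most 3 everywhere, and every slice of every member contains a point of load at least $1/2$.*

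*Proof.* We impose two kinds of constraints on $f\ge0$.

- *Packing.* For any two intersecting members, possibly equal, the load at the lower-left corner of their intersection is at most 2.
- *Covering.* For every slice of a member that is met by at most $2D$ members, the $f$-values of the members meeting it sum to at least 1.

This system is feasible by Lemma 3.3.

By Fact 3.1, there are $O(D|F|)$ packing constraints, each with at most $D$ variables. They can be listed by range searching. If $R$ intersects $g$ other members, then the set of members meeting a slice of $R$ changes $O(g)$ times as the slice moves upward. So there are $O(D|F|)$ distinct covering constraints, each with at most $2D$ variables. They can be listed by sweeping the neighbors of each $R$. The system thus has $O(D^2|F|)$ nonzero coefficients, and we apply Lemma 1.2 with $\varepsilon=1/2$.

Consider a point that lies in some member. The members containing it all contain the lower-left corner of their common intersection. This corner is determined by at most two of them, so it has a packing constraint. Hence the load is at most 3 everywhere.

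Finally, every slice contains a slice $\sigma$ that is inclusion-minimal among the slices of members of $F$ on the same line. By minimality, every member that meets $\sigma$ contains an endpoint of $\sigma$. There are at most $2D$ such members, so $\sigma$ has a covering constraint. One endpoint of $\sigma$ therefore has load at least $1/2$. ∎

### 3.2 Main algorithm.

#### Constructing a solution.

Let $A_1=M$. While $A_t\ne\emptyset$, we perform *stage* $t$:

1. Let $F_t$ consist of the members of $A_t$ that are not crossed by any member of $A_t$. This family is crossing-free.
2. Compute a function $f_t$ for $F_t$ by Lemma 3.4, and set $f_t=0$ on $M\setminus F_t$.
3. Let $A_{t+1}=\{R\in A_t: f_1(R)+\dots+f_t(R)<1\}$.

At the end, we apply Lemma 3.2 to the function $f_t$ with the largest $w(f_t)$.

#### Correctness.

Since crossing is a partial order, every member of $A_t$ belongs to $F_t$ or is crossed by a member of $F_t$. This gives our first property.

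**(P1)** Every slice of every member of $A_t$ contains a point whose $f_t$-load is at least $1/2$.

Call a point *hot* in stage $t$ if its $f_t$-load is at least $1/4$. A rectangle collects a total value below 1 before the stage in which it leaves, and at most 3 in that stage. The loads of a point therefore sum to at most $4D$ over all stages. This gives the second property.

**(P2)** Every point is hot in at most $H=16D$ stages.

We derive a bound on the number of stages from these two properties. The proof is a fractional version of the column construction of [21].

**Lemma 3.5.** *There are at most $192D$ stages.*

*Proof.* Suppose that $A_T\ne\emptyset$, and fix a horizontal line $\ell$ that meets a member of $A_T$. Let $C_0\subset\ell$ be a finite set with a point in every member of $M$ that meets $\ell$. We define $C_0\supseteq C_1\supseteq\dots\supseteq C_T$ by keeping a point $p\in C_{t-1}$ in $C_t$ if and only if at least one of the following holds:

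- **(i)** for some $s\in\{1,\dots,t\}$, the point $p$ is hot in more than a quarter of the stages $s,\dots,t$;
- **(ii)** the left or right neighbor of $p$ in $C_{t-1}$ is hot in stage $t$.

A point that is itself hot in stage $t$ satisfies (i) with $s=t$.

We claim that $C_t$ has a point in every $R\in A_t$ that meets $\ell$. By induction, $C_{t-1}$ has a point in every member of $A_t$ that meets $\ell$. By (P1), there is a point $z\in R\cap\ell$ with $f_t$-load at least $1/2$. Let $z^-$ and $z^+$ be the nearest points of $C_{t-1}$ weakly to the left and weakly to the right of $z$. They may coincide, or one may be missing.

Every member of $A_t$ that contains $z$ contains a point of $C_{t-1}$, and hence contains $z^-$ or $z^+$. So one of these points is hot in stage $t$. That point is kept by (i), and the other, if there is one, is kept by (ii). Since $R$ contains one of them, the claim follows.

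In particular, there is a point $p\in C_T$, and it satisfies (i) or (ii) in each of the $T$ stages. We count the two cases separately.

For (i), take the last stage $t$ in which it holds, together with a corresponding window $[s,t]$. Then take the last such stage before $s$, and continue in this way. The resulting windows are disjoint and cover all stages in which (i) holds. The point $p$ is hot in more than a quarter of each window. By (P2), the windows have total length at most $4H$.

For (ii), consider a point $p'$ that is the left neighbor of $p$ in some stage. It has this role during one run $[s,t]$ of consecutive stages. If $t<T$, then $p'\notin C_t$. In that case $p'$ fails (i) in stage $t$, so it is hot in at most a quarter of its run. At most one run ends at $T$, and its point is hot in at most $H$ stages. The runs are disjoint, so the left neighbor of $p$ is hot in at most $T/4+H$ stages. The same bound holds on the right.

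Altogether, $T\le4H+2(T/4+H)$, which gives $T\le12H=192D$. ∎

When the algorithm stops, $\sum_tf_t(R)\ge1$ for every $R\in M$. Thus $\sum_tw(f_t)\ge w(M)$, and the best stage has $w(f_t)\ge w(M)/(192D)$. Lemma 3.2 loses a further factor of 24.

#### Running time.

We find $F_t$ with one four-dimensional range query per member of $A_t$. By Lemma 3.4, each of the $O(D)$ stages then takes $m\cdot\mathrm{poly}(D,\log m)$ time. We have proved the following.

**Lemma 3.6.** *Given a multiset $M$ of $m$ weighted rectangles with depth at most $D$, one can deterministically find an independent set of weight at least $w(M)/(4608D)$ in $m\cdot\mathrm{poly}(D,\log m)$ time.*

We apply this lemma to the multiset of Theorem 2.6, and set $c=128\cdot4608$.

For a static instance with arbitrary positive weights, we first discard all rectangles whose weight is less than $1/(2n)$ times the largest weight. This loses at most half of the optimum. After scaling, we have $W=O(n)$.

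**Theorem 3.7.** *With access to the data structure of Theorem 2.6, a $c$-approximate maximum-weight independent set can be computed deterministically in $\widetilde O(1+\min\{n,\mathsf{opt}\})$ time, where $c$ is an absolute constant. In particular, for $n$ rectangles with arbitrary positive weights, an $O(1)$-approximation can be computed in $O(n\,\mathrm{polylog}\,n)$ time.*

## 4 Dynamic Independent Set

#### Data structures.

We keep the data structure $\mathcal D$ of Theorem 2.6. We also keep an independent set $I$ in a balanced search tree, together with its total weight. The *weight* of an update is the weight of the inserted or deleted rectangle. Updates of total weight $u$ change $\mathsf{opt}$ by at most $u$.

The updates are divided into *epochs*. At the start of an epoch, we require that $\mathcal D$ represent the current set $S$, and that
$$\mathsf{opt}_0\le3ck,\tag{4.1}$$
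where $k$ is the weight of $I$ and $\mathsf{opt}_0$ is the optimum at that moment. Initially, Theorem 3.7 establishes this in $\widetilde O(n)$ time.

#### Update.

During an epoch, we append each update to a queue. If the update deletes a member of $I$, we remove that member from $I$ immediately. Let $u$ be the total weight of the updates received so far in the epoch.

Meanwhile, we run a background job. It first applies Theorem 3.7 to $\mathcal D$, which is unchanged since the start of the epoch, and stores the resulting set $I'$ in a search tree. It then takes updates from the queue, applies them to $\mathcal D$, and removes deleted rectangles from $I'$. The job and the epoch end when the queue becomes empty.

The epoch has received at most $u$ updates. By (4.1), the job therefore needs at most $\beta(k+u)$ steps, for some $\beta=\widetilde O(1)$. On an update of weight $w$, we advance the job by up to $\lceil(4c+1)\beta w\rceil$ steps. The job thus ends no later than the first update after which $u\ge k/(4c)$. At that point, there are two cases.

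- If $u\le k/(2c)$, we replace $I$ by $I'$, by changing a pointer.
- Otherwise, we apply Theorem 3.7 at once to the updated structure $\mathcal D$, and replace $I$ by the result.

#### Correctness.

After an update that does not end the epoch, we have $u<k/(4c)$. Hence $w(I)\ge3k/4$ and $\mathsf{opt}\le3ck+k/4$, so $I$ is a $5c$-approximation.

Now consider the end of the epoch. In the first case, $u\le k/(2c)\le\mathsf{opt}_0/(2c)$. Therefore
$$w(I')\ge\frac{\mathsf{opt}_0}c-u\ge\frac{\mathsf{opt}_0}{2c}\qquad\text{and}\qquad\mathsf{opt}\le\mathsf{opt}_0+u\le\frac32\,\mathsf{opt}_0.$$
So (4.1) holds for the next epoch. In the second case, it holds by Theorem 3.7.

#### Update time.

The background work during an update of weight $w$ takes $\widetilde O(w)$ time. It remains to bound the recomputation in the second case. Let $w$ be the weight of the last update of the epoch. Then $u-w\le k/(4c)<u/2$, so $u<2w$ and $k<2cu<4cw$. It follows that $\mathsf{opt}\le3ck+u=O(w)$, and the recomputation also takes $\widetilde O(w)$ time.

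**Theorem 4.1.** *There is a deterministic data structure that maintains an $O(1)$-approximate maximum independent set of at most $n$ axis-aligned rectangles, with $\mathrm{polylog}\,n$ worst-case time per insertion or deletion. More generally, for weights in $[1,W]$, it maintains an $O(1)$-approximate maximum-weight independent set, and an update of weight $w$ takes $w\cdot\mathrm{polylog}(nW)$ worst-case time. The construction time is $\widetilde O(n)$. Size, membership, and reporting queries take $O(1)$, $O(\log n)$, and $O(1+|I|)$ time, respectively, where $I$ is the maintained solution.*

#### Remark.

A linear dependence on $w$ is unavoidable for any data structure that lists the changes to its solution. Take $r$ disjoint rectangles of weight 1, and repeatedly insert and delete a rectangle of weight $w=(\alpha+1)r$ that contains them all. An $\alpha$-approximate solution must then change by at least $r/\alpha=\Omega(w/\alpha^2)$ rectangles in every update. This argument does not apply to implicitly represented solutions.

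## 5 Dynamic Piercing Set

In this section, all weights are 1, and $\tau$ is the minimum number of points that pierce $S$. We read $\log\log x$ as 1 for $x\le4$. The centers of the cells of the nonempty buckets pierce $S$, so
$$\mathsf{opt}\le\tau\le K\le\Delta\cdot\mathsf{opt}.$$
We use the following construction of weak nets, whose size bound goes back to Aronov, Ezra, and Sharir [4].

**Lemma 5.1 ([2]).** *Given a multiset $P$ of points in the plane and $\varepsilon\in(0,1)$, one can compute $O(\varepsilon^{-1}\log\log\varepsilon^{-1})$ points that pierce every rectangle containing at least $\varepsilon|P|$ points of $P$. The expected time is $O(|P|+\varepsilon^{-1}\mathrm{polylog}\,\varepsilon^{-1})$.*

#### Constructing a solution.

Assume $S\ne\emptyset$, and run the algorithm of Section 2. Each point of an optimal piercing set lies in at most $D$ members of $M$, so $|M|\le D\tau$. By (2.3),
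$$\sum_{j=1}^J\varphi_j\le16J\tau+1.$$
Choose the phase $j$ with the smallest $\varphi_j$. Write $\varphi=\varphi_j$ and $\lambda=\lambda_j$, and let $\mu$ be the mass at the end of this phase. Together with Lemma 2.5, the inequality above gives $1/2\le\varphi\le17\tau$.

The masses of all cells sum to $L^2\lambda\varphi$, so fewer than $\varphi$ cells have mass greater than $L^2\lambda$. We put the center of every nonempty heavy bucket's cell into the solution. This pierces all rectangles in those buckets.

For every other nonempty bucket $(B,1)$, we collect the rectangles $Q\in\mathcal G(B,\lambda)$ with $\mu(Q)>\lambda/2$. Let $\mathcal Q$ be the resulting family, which has size $\widetilde O(K)$. By (2.2), each rectangle $R$ in such a bucket has $\mu(R)>\lambda$. By Lemma 2.2, it contains a rectangle $R^-\in\mathcal Q$. So it suffices to pierce $\mathcal Q$.

Each member of $\mathcal Q$ holds more than a $1/(2\varphi)$ fraction of the total mass. We draw a multiset $P$ of $\Theta(\varphi\log n)$ independent points, with probabilities proportional to $\mu$. Each draw takes $\widetilde O(1)$ time, by repeated halving with mass queries.

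For a sufficiently large constant in the sample size, Chernoff's bound and a union bound show that, with probability at least $1/2$, every member of $\mathcal Q$ contains at least $|P|/(4\varphi)$ sample points. We test this by range counting, and resample if the test fails. Lemma 5.1 with $\varepsilon=1/(4\varphi)$ then pierces $\mathcal Q$ with $O(\tau\log\log\tau)$ points.

Finally, we return to the original coordinates. We replace each coordinate $a$ of a solution point by the value of the last endpoint whose label is at most $a$. If there is no such endpoint, the point pierces nothing and is dropped. Every rectangle that contained the point still contains it. The whole construction takes $\widetilde O(K)=\widetilde O(\mathsf{opt})$ expected time.

#### Update.

We apply every update immediately to the data structure of Theorem 2.6. On an insertion, we add a corner of the new rectangle to the piercing set. On a deletion, we leave the piercing set unchanged.

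Whenever we construct a new piercing set, we also compute an independent set by Theorem 3.7. If it has size $k$, the next construction takes place after $\max\{1,\lfloor k/2\rfloor\}$ updates.

Let $\tau_0\ge k$ be the piercing number at the last construction. Until the next one, we have $\tau\ge\tau_0/2$, and at most $\tau_0/2$ points are added. The approximation factor therefore remains $O(\log\log\tau)$. At the next construction, $\mathsf{opt}=O(k+1)$, so its expected cost is $\widetilde O(1)$ per update.

**Theorem 5.2.** *There is a Las Vegas data structure that maintains a piercing set of size $O(\tau\log\log\tau)$ for at most $n$ axis-aligned rectangles, with $\mathrm{polylog}\,n$ expected amortized time per insertion or deletion.*

## 6 Conclusion and Future Work

We have shown that a constant-factor approximation to the maximum independent set of rectangles can be maintained in polylogarithmic time. Several questions remain.

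- For arbitrary weights, can a constant-factor approximation be maintained implicitly in polylogarithmic time? Our rebuilding strategy is expensive when heavy rectangles are updated often.
- How small can the approximation factor be with polylogarithmic update time? Our constant is far from the factor $2+\varepsilon$ of [13, 14].
- Does Theorem 5.2 extend to boxes in higher dimensions? The light and heavy cells generalize, but the mass queries of Lemma 2.1 rely on a planar sweep.
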